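# The concurrent normals conjecture is false, and Grünbaum's concurrence conjectures hold generically, in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The concurrent normals conjecture asserts that every convex body in $\mathbb R^n$ has an interior point lying on $2n$ normals. We disprove it for all large $n$, by constructing smooth bodies with $O(n^{\log_3 2})$ normals through every point. The conjecture also fails on an open set of smooth bodies. In contrast, a generic smooth convex body has an interior point that is the centroid of superpolynomially many hyperplane sections, and an interior point on superpolynomially many affine diameters. Grünbaum asked for $n+1$ in both cases.

## 1. Introduction

Three classical conjectures assert that every convex body $K\subset\mathbb R^n$ has an interior point that

* **(N)** lies on the normals from at least $2n$ boundary points [CFG, A3];
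* **(S)** is the centroid of at least $n+1$ hyperplane sections [G1];
* **(D)** lies on at least $n+1$ affine diameters, that is, chords whose endpoints lie on distinct parallel supporting hyperplanes [G2].

Grünbaum and Loewner asked what happens in (S) if the point must be the centroid of $K$. Myroshnychenko, Tatarko and Yaskin [MTY] for $n\ge5$, and Wang, Xiong and Yang [WXY] for all $n\ge3$, showed that there may then be only one section. The proof in [WXY] constructs one function on the sphere with few critical points. When the point is free, one must control an $n$-parameter family of functions at once.

**Previous results.** Conjecture (N) is classical for $n=2$. Heil [H] proved it for $n=3$, and Pardon [P] for $n=4$ and $C^{1,1}$ boundary. It holds for centrally symmetric bodies by Lusternik–Schnirelmann theory. For general smooth bodies in higher dimensions, six concurrent normals are known; see [H, GP]. Ellipsoids show that $2n$ cannot be increased. To my knowledge, no body with fewer was known in any dimension.

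Conjecture (S) was proved for $n=3$ by Patáková, Tancer and Wagner [PTW]. Jiao and Zhu [JZ] found five sections for all $n\ge3$, which settles $n=4$. Karasev [K] and Blagojević and Karasev [BK] gave bounds for (S), and for (D) with $K$ strictly convex, that depend on the binary expansion of $n$. They obtain $n/2+1$ when $n=2^\ell-2$. Bodies that are typical in the Hausdorff metric have points on infinitely many affine diameters [BZ], but such bodies are not $C^2$.

**New results.** Let $\mathcal K^n_+$ be the space of convex bodies with $C^\infty$ boundary of positive curvature, with the $C^\infty$ topology. Let $N(K)$ be the supremum, over all $p\in\mathbb R^n$, of the number of boundary points whose normal line contains $p$.

**Theorem 1.** *There is an absolute constant $C$ such that, for every $n\ge11$, the inequality $N(K)\le\frac43n+C$ holds on a nonempty open subset of $\mathcal K^n_+$. This subset contains a body whose support function on the sphere is a polynomial. In particular, (N) is false for all sufficiently large $n$.*

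Even the conjectured order of growth is wrong.

**Theorem 2.** *There is an absolute constant $C$ such that, for every $n\ge2$, there are bodies $K\in\mathcal K^n_+$ arbitrarily close to the ball with*
$$N(K)\le C\,n^{\log_32},\qquad \log_32=0.6309\ldots$$

Conjectures (S) and (D) lead to *odd* functions on the sphere, and they behave very differently.

**Theorem 3.** *Let $k\ge1$ and $2(k^2+2)^2\log_2(2n)<n$. Every $K$ in an open dense subset of $\mathcal K^n_+$ has an interior point that is the centroid of at least $2^k$ hyperplane sections, and an interior point on at least $2^k$ affine diameters.*

For large $n$ this gives $\exp\big(c(n/\log n)^{1/4}\big)$ sections and diameters. Taking $k=\lfloor\log_2n\rfloor+1$ proves (S) and (D) for generic smooth bodies when $n\ge2^{25}$.

I do not determine the first dimension in which (N) fails. For arbitrary bodies, (S) and (D) remain open.

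**Idea of the counterexample.** For an ellipsoid with three clusters of nearly equal axes, each cluster contributes many normals near a subspace. The three subspaces meet at the centre. We let the axis lengths depend on a few auxiliary coordinates, so that the three exceptional sets have no common point. This saves a third of the normals, and the construction can be iterated. Its core is the planar Lemma 5.

## 2. Preliminaries

For $u\in S^{n-1}$ write $p^\top=p-\langle p,u\rangle u$, and let $\nabla^S$ be the spherical gradient. If $K\in\mathcal K^n_+$ has support function $h_K$, its boundary point with outer normal $u$ is $\nabla^Sh_K(u)+h_K(u)u$. The normal line there contains $p$ exactly when $\nabla^Sh_K(u)=p^\top$. For $h\in C^\infty(S^{n-1})$ put
$$N(h)=\sup_{p\in\mathbb R^n}\#\{u\in S^{n-1}:\nabla^Sh(u)=p^\top\}.$$
For small $t>0$, the function $1+th$ is the support function of a body $K\in\mathcal K^n_+$, and $N(K)=N(h)$. So it suffices to construct functions with small $N(h)$.

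If $h$ is defined on $\mathbb R^n$, the solutions of $\nabla^Sh=p^\top$ correspond to the zeros of the *Lagrange map*
$$L_{h,p}(u,\mu)=\big(\nabla h(u)-2\mu u-p,\ |u|^2-1\big).$$

Convergence in $C^\infty$ means locally uniform convergence of all derivatives. We use the implicit function theorem in its uniform form. If equations converge in $C^\infty$ to an equation satisfying its hypotheses, then their implicit functions exist and are unique on fixed neighbourhoods, and converge in $C^\infty$. We also use the following fact.

**(H)** A vector field on the sphere that is $C^1$-close to $e^\top$, where $|e|=1$, has exactly two zeros, both simple.

The *multiplicity* of a zero of an analytic map between spaces of equal dimension is the dimension of its local algebra. It is finite exactly when the zero is isolated over $\mathbb C$. It then equals the number of nearby complex preimages of a small regular value, and total multiplicity is conserved under small holomorphic perturbations [AGV, §5]. For smooth perturbations we have:

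**(M)** Suppose $L:\mathbb R^m\to\mathbb R^m$ is polynomial, its real zeros have total multiplicity at most $M$, and $L_k\to L$ in $C^\infty$. Then $L_k$ has at most $M$ zeros in any given compact set, for all large $k$.

Indeed, by the Malgrange preparation theorem, a smooth equidimensional germ whose local algebra has dimension $d$ is at most $d$-to-one [GG, Ch. VII, §2]. Every subsequence of $(L_k)$ has a further subsequence, converging fast enough, that lies in a smooth family $L_t$ with $L_0=L$, at parameters tending to $0$. The map $(y,t)\mapsto(L_t(y),t)$ has the same local algebras at $t=0$ as $L$. This gives (M).

**Lemma 4.** *Let $d\ge2$ and $\eta\ne0$, and let $f$ be a polynomial on $\mathbb R^m$ of degree less than $2d$. Put*
$$\tilde f=f+\eta\sum_{j=1}^m3^{-j(d-1)}u_j^{2d}.$$
*For every $p$, the complex zeros of $L_{\tilde f,p}$ have total multiplicity at most $2(2d-1)^m$.*

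*Proof.* By Bézout's theorem it suffices to show that the zero set is finite. Otherwise it is unbounded. On this set $\mu$ is a polynomial in $u$, so $u$ is unbounded. A limiting direction $z\in\mathbb C^m\setminus\{0\}$ satisfies $\sum z_j^2=0$ and $3^{-j(d-1)}z_j^{2d-1}=cz_j$ for some $c$. Thus each nonzero coordinate has $|z_j|^2=3^j|c|^{1/(d-1)}$. The last nonzero term of $\sum z_j^2$ then exceeds all the others together in absolute value, a contradiction. ∎

## 3. Three functions on a disc

Let $D$ be the closed unit disc in $\mathbb R^2$.

**Lemma 5.** *There are polynomials $g,\lambda_1,\lambda_2,\lambda_3$, with $\lambda_1<\lambda_2<\lambda_3$ on $D$, such that the functions $g_i=g+(1-|w|^2)\lambda_i$ satisfy*
$$\nabla g_1(D)\cap\nabla g_2(D)\cap\nabla g_3(D)=\varnothing.$$

*Proof.* The conditions on $g,\lambda_i$ are open in $C^1(D)$, so it suffices to find smooth functions.

Fix a smooth $\kappa:\mathbb R\to[0,1]$ that is $0$ on $[-0.9,0.9]$ and $1$ outside $(-0.95,0.95)$. For small $\delta>0$, choose $b\in C_c^\infty(-\delta,\delta)$ with $b'(0)=3$ and $-\delta\le b'\le3$. (Take for $b'$ a narrow spike balanced by a shallow negative part.) Then $|b|\le6\delta$. Set
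$$\begin{aligned}
g_1&=(w_1+w_2)^2-1+\kappa(w_1)b(w_2),\\
g=g_2&=2w_1w_2+b(w_2),\\
g_3&=1-(w_1-w_2)^2+\kappa(w_1)b(w_2).
\end{aligned}$$
The function $\zeta=(1-\kappa(w_1))b(w_2)/(1-|w|^2)$ is smooth, supported in the interior of $D$, and $O(\delta)$. The $g_i$ have the required form, with $\lambda_1=-1-\zeta$, $\lambda_2=0$ and $\lambda_3=1-\zeta$.

Let
$$\Omega=\{(\xi,\eta):\xi=\eta\}\ \cup\ \{\xi>\tfrac32,\ \eta>\tfrac32\}\ \cup\ \{\xi<-\tfrac32,\ \eta<\tfrac32\}.$$
Let $(\xi,\eta)$ be either $(\partial_1g_1,\partial_2g_1)$ or $(-\partial_1g_3,\partial_2g_3)$, evaluated at $w\in D$. If $|w_1|\le0.9$ or $|w_2|\ge\delta$, then $\xi=\eta$. Otherwise
$$\xi=2w_1+O(\delta),\qquad 2w_1-O(\delta)\le\eta\le2w_1+3+O(\delta).$$
In both cases $(\xi,\eta)\in\Omega$ when $\delta$ is small.

A common point $(\xi,\eta)$ of $\nabla g_1(D)$ and $\nabla g_3(D)$ therefore has both $(\xi,\eta)$ and $(-\xi,\eta)$ in $\Omega$. If $|\xi|>\frac32$, this gives both $\eta>\frac32$ and $\eta<\frac32$. Hence $|\xi|\le\frac32$ and $\eta=\xi=-\xi$, so the point is the origin.

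Finally, $\nabla g_2=(2w_2,\ 2w_1+b'(w_2))$ never vanishes on $D$. When $w_2=0$, its second coordinate is $2w_1+3\ge1$. ∎

## 4. The model

Let $a=(a_1,a_2,a_3)$ be positive integers and $n=8+a_1+a_2+a_3$. Write
$$u=(v,x_1,x_2,x_3)\in\mathbb R^8\oplus\mathbb R^{a_1}\oplus\mathbb R^{a_2}\oplus\mathbb R^{a_3},\qquad p=(p_0,p_1,p_2,p_3).$$
Given a polynomial $F(v,\rho_1,\rho_2,\rho_3)$, put
$$f(u)=F(v,|x_1|^2,|x_2|^2,|x_3|^2),$$
and let $F_i$ be $\partial F/\partial\rho_i$ evaluated at the same point. Write $\bar f$ for $f$ in the case $a=(1,1,1)$.

For fixed $i$, write $u=(X,x_i)$, where $X$ lies in the subspace $\{x_i=0\}$. Let $\mathbb B_i$ be the closed unit ball of this subspace. Substituting $|x_i|^2=1-|X|^2$ in $f$ gives a polynomial $G_i(X)$.

A *slice through $p$* is a subspace $V=\mathbb R^8\oplus\mathbb Re_1\oplus\mathbb Re_2\oplus\mathbb Re_3$ containing $p$, with $e_j\in S^{a_j-1}$. Under the identification $V\cong\mathbb R^{11}$ we have $f|_V=\bar f$, and $\nabla f$ is tangent to $V$ along $V$.

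**Lemma 6.** *There are a polynomial $F$ and a constant $M$ such that, for every $a$:*

* *(a) $F_1<F_2<F_3$ on $S^{n-1}$;*
* *(b) $\nabla G_i$ is injective on $\mathbb B_i$ and has invertible differential there;*
* *(c) the sets $\nabla G_i(\mathbb B_i)\subset\mathbb R^n$, $i=1,2,3$, have no common point;*
* *(d) for each $\bar p\in\mathbb R^{11}$, the zeros of $L_{\bar f,\bar p}$ have total multiplicity at most $M$.*

*Proof.* First let $a=(1,1,1)$. Write $v=(w,y_1,y_2,y_3)\in(\mathbb R^2)^4$. For small $\sigma>0$, take
$$F=g(w)+\sum_{j=1}^3\lambda_j(w)\big(|y_j|^2+\rho_j\big)+\sigma\langle w,y_1+y_2+y_3\rangle.$$
Then (a) holds, and
$$G_i=g_i(w)+\sum_{j\ne i}(\lambda_j-\lambda_i)\big(|y_j|^2+|x_j|^2\big)+\sigma\langle w,y_1+y_2+y_3\rangle.$$
With $j\ne i$, the components of $\nabla G_i$ are
$$\begin{aligned}
\nabla_{y_i}G_i&=\sigma w,\\
\nabla_{y_j}G_i&=2(\lambda_j-\lambda_i)y_j+\sigma w,\\
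\nabla_{x_j}G_i&=2(\lambda_j-\lambda_i)x_j,\\
\nabla_wG_i&=\nabla g_i+\sum_{j\ne i}\big(|y_j|^2+|x_j|^2\big)\nabla(\lambda_j-\lambda_i)+\sigma(y_1+y_2+y_3).
\end{aligned}$$
They determine, successively and smoothly, first $w$, then $y_j$ and $x_j$, and finally $y_i$. This proves (b).

Suppose $p\in\nabla G_i(\mathbb B_i)$ for all $i$. Then every $x_j$-component of $p$ is zero, and every $y_j$-component has norm at most $\sigma$. At the preimage of $p$ in $\mathbb B_i$ we get $x_j=0$ and $y_j=O(\sigma)$ for $j\ne i$. Hence the $w$-component of $p$ is within $O(\sigma)$ of each compact set $\nabla g_i(D)$. For small $\sigma$ this contradicts Lemma 5, so (c) holds.

Properties (a)–(c) persist under small perturbations of $F$. Add to $\bar f$ the term of Lemma 4, with $\eta$ small. This term is a polynomial in $v$ and the $x_j^2$, so we obtain a new $F$ that also satisfies (d).

Now let $a$ be arbitrary. Property (a) is unchanged. The $x_j$-component of $\nabla G_i$ is $2(F_j-F_i)x_j$, with $F_j\ne F_i$. So all preimages of $p$ lie in any slice through $p$. Injectivity and (c) therefore follow from the case $a=(1,1,1)$. At a point of a slice, the Hessian of $G_i$ is the direct sum of its Hessian along the slice and the maps $2(F_j-F_i)\mathrm{Id}$ on $e_j^\perp$, $j\ne i$. It is therefore invertible. ∎

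Fix $F$ and $M$ from now on. Put $\nu_j=F_j-\mu$. The $x_j$-component of $L_{f,p}=0$ reads $2\nu_jx_j=p_j$. For fixed $i$, write $x=x_i$, $\nu=\nu_i$ and $p=(P,q)$ with $q=p_i$. Modulo $|u|^2-1$ we have $\nabla G_i=\nabla_Xf-2F_iX$. So $L_{f,p}=0$ is equivalent, with the same local algebras, to
$$\nabla G_i(X)+2\nu X=P,\qquad 2\nu x=q,\qquad |X|^2+|x|^2=1.\tag{1}$$

Call a real zero *$i$-resonant* if $\nu_i=0$. At such a zero, $q=0$ and $P=\nabla G_i(X)$. Properties (b) and (c) give:

**(R)** For each $p$, there are $i$-resonant zeros for at most two indices $i$. For each such $i$, all $i$-resonant zeros have the same $X$-coordinate $X^*$, and the Hessian of $G_i$ at $X^*$ is invertible.

## 5. Proof of Theorem 1

Choose the $a_i$ as equal as possible, so that $1\le a_i\le n/3$. Put
$$h^\varepsilon=f+\varepsilon\sum_{i=1}^3\sum_{l=1}^{a_i}l\,x_{il}^2.$$

**Claim.** For small $\varepsilon>0$ and all $p$, the real zeros of $L_{h^\varepsilon,p}$ have total multiplicity at most $4n/3+3M$.

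Suppose this fails for $\varepsilon_k\to0$ and points $p^k$. By (H) the $p^k$ are bounded, so we may assume $p^k\to p$. The real zeros then approach the real zero set of $L_{f,p}$. We count them near its non-resonant and resonant parts.

*Non-resonant zeros.* A zero of $L_{f,p}$ with all $\nu_j\ne0$ lies over a slice through $p$. Near it, the equations transverse to the slice are $2\nu_jx_j^\perp=0$, where $x_j^\perp$ is the component orthogonal to $e_j$. So its multiplicity equals that of the corresponding zero for $\bar f$. By (d), these zeros contribute at most $M$ in total.

*Resonant zeros.* Fix an index $i$ with $i$-resonant zeros. Use the notation of (1), with $p^k=(P^k,q^k)$, so that $q^k\to0$. By (R), the perturbed first equation of (1) has a unique solution $X_k(\nu)$ near $X^*$. It is holomorphic on a fixed disc $|\nu|\le\nu_0$ and converges there to the solution $X_\infty(\nu)$ of the unperturbed equation.

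Put $R_k=1-X_k\cdot X_k$ and $R=1-X_\infty\cdot X_\infty$, using the complex bilinear product. The remaining equations are
$$2(\nu+\varepsilon_kl)x_l=q^k_l\quad(1\le l\le a_i),\qquad\sum_lx_l^2-R_k(\nu)=0.\tag{2}$$

Let $d\ge0$ be the order of vanishing of $R$ at $0$. Then $d\le M$. Indeed, if $R(0)=0$, the corresponding zero for $\bar f$ has local algebra $\mathbb R[[s,\nu]]/(\nu s,\ s^2-R(\nu))$, whose quotient by $s$ has dimension $d$. Shrink $\nu_0$ so that $R$ has no zeros in $0<|\nu|\le\nu_0$.

At every complex solution of (2), $\nu$ is a zero of the holomorphic function
$$\prod_l(\nu+\varepsilon_kl)^2\cdot\Big(R_k(\nu)-\sum_l\frac{(q^k_l)^2}{4(\nu+\varepsilon_kl)^2}\Big).$$
This function converges to $\nu^{2a_i}R(\nu)$. By Rouché's theorem it has $2a_i+d$ zeros in the disc for large $k$. Each $\nu$ gives at most two solutions $x$, so the solutions are isolated.

Now replace the right-hand side $(q^k,0)$ of (2) by a nearby regular value whose first $a_i$ coordinates are nonzero. The Rouché count is unchanged, and now $\nu$ determines $x$. Hence the solutions of (2) with $|\nu|<\nu_0$ have total multiplicity at most $2a_i+d\le2n/3+M$.

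By (R), at most two indices $i$ occur. The total is at most $M+2(2n/3+M)$, which proves the claim.

Fix such an $\varepsilon$. Suppose $\tilde h_k\to h^\varepsilon$ in $C^\infty(S^{n-1})$, and let the $p^k$ be arbitrary. Apply (H) along subsequences with $|p^k|\to\infty$, and (M) along convergent subsequences. For large $k$, the equation $\nabla^S\tilde h_k=(p^k)^\top$ then has at most $4n/3+3M$ solutions. So $N\le4n/3+3M$ on a neighbourhood of the polynomial $h^\varepsilon$. ∎

## 6. Proof of Theorem 2

We replace the quadratic forms of Section 5 by functions constructed inductively. The induction needs a slightly stronger property than a bound on $N(h)$.

**Definition.** A function $h\in C^\infty(S^{n-1})$ is *$N$-tame* if the following holds. For every bounded sequence $p^k\in\mathbb R^n$ and every sequence $T_k\to1$ in $C^\infty(\mathbb R^2)$, the equation
$$\nabla^Sh(u)=T_k\big(h(u),\langle p^k,u\rangle\big)\,(p^k)^\top\tag{3}$$
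has at most $N$ solutions for all large $k$.

Constant sequences show that then $2\le N(h)\le N$. On $S^0$, both points count as solutions. By Lemma 4 and (M), every sphere carries a function that is $N$-tame for some $N$.

**Proposition 7.** *Suppose $h_i\in C^\infty(S^{a_i-1})$ is $N$-tame for $i=1,2,3$. Define $H_i^\varepsilon$ on $\mathbb R^{a_i}$ by $H_i^\varepsilon(0)=0$ and*
$$H_i^\varepsilon(r\theta)=e^{-1/(\varepsilon r)}h_i(\theta),\qquad r>0,\ |\theta|=1.$$
*For small $\varepsilon>0$, the function $h^\varepsilon=f+\sum_iH_i^\varepsilon(x_i)$ is $(2N+M)$-tame on $S^{n-1}$.*

This implies Theorem 2. Let $t(n)$ be the least $N$ for which $S^{n-1}$ carries an $N$-tame function. For $n\ge11$, choosing $1\le a_i\le n/3$ gives
$$t(n)+M\le2\max_i\big(t(a_i)+M\big).$$
By induction, $t(n)+M\le Cn^{\log_32}$ with $C=\max_{n\le10}(t(n)+M)$.

*Proof of Proposition 7.* On bounded sets, for $0<\varepsilon\le1$ and all $j,m$,
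$$|D^jH_i^\varepsilon(x)|\le C_{j,m}(\varepsilon|x|)^m.\tag{4}$$
In particular, $h^\varepsilon$ is smooth and tends to $f$ in $C^\infty$.

Suppose the proposition fails for some $\varepsilon_k\to0$. Write $h^k$ and $H_i^k$ for the corresponding functions. For each $k$, choose a sufficiently late offending term $(p^k,T_k)$ of a sequence that violates tameness of $h^k$. We can arrange that:

* equation (3) for $h^k$ has more than $2N+M$ solutions;
* $T_k\to1$ in $C^\infty(\mathbb R^2)$;
* $\tau_k(u):=T_k(h^k(u),\langle p^k,u\rangle)$ tends to $1$ in $C^1(S^{n-1})$.

By (H) the $p^k$ are bounded, so assume $p^k\to p$. The solutions correspond to the zeros of
$$L_k(u,\mu)=\big(\nabla h^k-2\mu u-\tau_kp^k,\ |u|^2-1\big).$$
These zeros lie in a fixed compact set, and $L_k\to L_{f,p}$ in $C^\infty$. The $x_i$-component of $L_k=0$ is
$$2\nu_ix_i+\nabla H_i^k(x_i)=\tau_kp_i^k.\tag{5}$$

Call a solution *$i$-inner* if $|\nu_i|<(\varepsilon_k|x_i|)^4$. Call it *outer* if it is not $i$-inner for any $i$. Limits of $i$-inner solutions are $i$-resonant. By (R), for large $k$ there are $i$-inner solutions for at most two indices. The following two steps therefore give a contradiction.

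**Step 1. For large $k$ there are at most $M$ outer solutions.**

Fix a smooth $\psi:\mathbb R\to\mathbb R$ with $\psi(t)=1/(2t)$ for $|t|\ge1$. Set
$$E_i^k(x,\nu)=(\varepsilon_k|x|)^{-4}\,\psi\Big(\frac{\nu}{(\varepsilon_k|x|)^4}\Big)\,\nabla H_i^k(x),\qquad E_i^k(0,\nu)=0.$$
All derivatives of $\psi$ are bounded. By (4), $E_i^k$ is smooth and tends to $0$ in $C^\infty$.

Let $\Theta_k$ be the map of $(u,\mu)$-space that replaces each $x_i$ by $x_i'=x_i+E_i^k(x_i,\nu_i)$. It tends to the identity. On any fixed ball it is therefore an embedding for large $k$, and its inverse also tends to the identity in $C^\infty$.

At an outer solution we have $\nabla H_i^k=2\nu_iE_i^k$, so (5) becomes $2\nu_ix_i'=\tau_kp_i^k$. Moreover, $\nu_i=0$ forces $x_i=x_i'=0$. Hence $\Theta_k$ maps all outer solutions into $V_k\times\mathbb R$, where $V_k$ is a slice through $p^k$.

Let $\iota_k:\mathbb R^{12}\to V_k\times\mathbb R$ be the natural isometry. After passing to a subsequence, the $\iota_k$ converge. The outer solutions give distinct zeros, in a fixed compact set, of
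$$\iota_k^{*}\circ L_k\circ\Theta_k^{-1}\circ\iota_k.$$
These maps converge in $C^\infty$ to $L_{\bar f,\bar p}$ for some $\bar p$. Now apply (M) and (d).

**Step 2. For each $i$ and large $k$, there are at most $N$ $i$-inner solutions.**

Otherwise, pass to a subsequence on which there are more than $N$. Use the notation of (1), with $p^k=(P^k,q^k)$. Write
$$x=r\theta,\qquad\varepsilon=\varepsilon_k,\qquad\chi(r)=e^{-1/(\varepsilon r)}.$$
We have $q^k\to0$, and the $i$-inner solutions satisfy $r>0$ and $(X,\nu)\to(X^*,0)$ uniformly.

*Eliminating $X$.* On the sphere, $h^k=G^k(X)+H_i^k(x)$, where $G^k\to G_i$ in $C^\infty$. Put $A=\chi(r)h_i(\theta)$ and $B=r\langle q^k,\theta\rangle$. The $X$-component of $L_k=0$ is
$$\nabla G^k(X)+2\nu X=T_k\big(G^k(X)+A,\ \langle P^k,X\rangle+B\big)P^k.$$
Regard $(\nu,A,B)$ as independent parameters near $0$. By (R), this equation has a unique solution $X_k(\nu,A,B)$ near $X^*$. It converges in $C^\infty$ to a function of $\nu$ alone.

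Let $R_k=1-|X_k|^2$, and let $U_k$ be the value of $T_k$ along this solution. Then $R_k\to R(\nu)$ for some function $R$, and $U_k\to1$, both in $C^\infty$. The sphere condition and the radial and tangential parts of (5) become
$$r^2=R_k(\nu,A,B),\tag{6}$$
$$2\nu r+\chi'(r)h_i(\theta)=U_k(\nu,A,B)\,\langle q^k,\theta\rangle,\tag{7}$$
$$r^{-1}\chi(r)\,\nabla^Sh_i(\theta)=U_k(\nu,A,B)\,(q^k)^\top.\tag{8}$$

*Rescaling.* At an $i$-inner solution, (4) and (5) give $q^k=O(r(\varepsilon r)^4)$. Hence $\nu$, $A$ and $B$ are $O((\varepsilon r)^4)$. By (6),
$$r^2=R_k(0,0,0)+O((\varepsilon r)^4).$$
So $r_k=R_k(0,0,0)^{1/2}$ is positive and bounded, and $r/r_k\to1$ uniformly over the $i$-inner solutions. Put $\delta_k=(\varepsilon r_k)^4$ and
$$\nu=\delta_k\hat\nu,\qquad r^2=r_k^2+\delta_k\hat\rho,\qquad q^k=\delta_kr_k\hat q^k,\qquad\alpha=h_i(\theta),\qquad\beta=\langle\hat q^k,\theta\rangle.$$
The vectors $\hat q^k$ are bounded. So are the values of $\hat\nu,\hat\rho,\alpha,\beta$ at the $i$-inner solutions.

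Now regard $(\hat\nu,\hat\rho,\alpha,\beta)$ as independent variables in a large fixed ball. The following limits hold with all derivatives in these variables. Since $r/r_k=(1+\varepsilon^4r_k^2\hat\rho)^{1/2}$, we have
$$\frac r{r_k}\to1,\qquad\log\frac{\chi(r)}{\chi(r_k)}=\frac{1-r_k/r}{\varepsilon r_k}=O(\varepsilon^3r_k)\to0.$$
Also $\chi(r_k)=o((\varepsilon r_k)^m)$ for every $m$. Therefore
$$\frac A{\delta_k}\to0,\qquad\frac{\chi'(r)}{\delta_kr_k}\to0,$$
while $B/\delta_k=rr_k\beta$ is bounded with all its derivatives.

Subtract $r_k^2$ from (6) and divide by $\delta_k$. Divide (7) by $\delta_kr_k$. Since $\partial_AR_k$ and $\partial_BR_k$ tend to $0$, the resulting equations converge in $C^\infty$ to
$$\hat\rho=R'(0)\hat\nu,\qquad2\hat\nu=\beta.$$
This linear system is invertible in $(\hat\nu,\hat\rho)$. For large $k$, equations (6) and (7) therefore determine $\hat\nu$ and $\hat\rho$ uniquely as functions of $(\alpha,\beta)$. These functions converge in $C^\infty$ on a fixed disc containing all relevant $(\alpha,\beta)$ well inside it. In particular, $\theta$ determines the $i$-inner solution.

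*Using tameness.* Substituting these functions into (8) gives
$$\nabla^Sh_i(\theta)=T_k'\big(h_i(\theta),\langle\hat q^k,\theta\rangle\big)\,(\Lambda_k\hat q^k)^\top,\tag{9}$$
where
$$\Lambda_k=\frac{\delta_kr_k^2}{\chi(r_k)}\to\infty,\qquad T_k'=U_k\,\frac{r\,\chi(r_k)}{r_k\,\chi(r)}\to1\quad\text{in }C^\infty.$$
Extend $T'_k$ to $\mathbb R^2$ by cutting off $T_k'-1$.

If $\Lambda_k\hat q^k$ has a bounded subsequence, apply the tameness of $h_i$ to it, with the functions $(\alpha,t)\mapsto T_k'(\alpha,t/\Lambda_k)$. Along this subsequence, (9) eventually has at most $N$ solutions. Otherwise $|\Lambda_k\hat q^k|\to\infty$, and by (H) equation (9) eventually has $2\le N$ solutions. Both cases contradict our assumption. ∎

## 7. Proof of Theorem 3

We show that oddness forces a very degenerate critical point, and then split it into many nondegenerate ones. The use of the $K$-theory of projective space to bound families of matrices goes back to Adams, Lax and Phillips [ALP].

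**Lemma 8.** *Let $1\le s\le n$. Let $J:S^{n-1}\to\mathbb R^{n\times n}$ be continuous and odd, with $\dim\ker J(u)<s$ for all $u$. Then $n\le2s^2\log_2(2n)$.*

*Proof.* Let $\mathrm{Gr}$ be the Grassmannian of $s$-planes in $\mathbb C^n$, with tautological bundle $E$. Let $\gamma$ be the complexified tautological line bundle on $\mathbb{RP}^{n-1}$. We use three standard facts from complex $K$-theory [A; Kb, Ch. IV].

* $K^0(\mathbb{RP}^{n-1})=\mathbb Z[\gamma]/(\gamma^2-1,\ 2^e(\gamma-1))$, where $e=\lfloor(n-1)/2\rfloor$.
* $K^0(\mathbb{RP}^{n-1}\times\mathrm{Gr})=K^0(\mathbb{RP}^{n-1})\otimes K^0(\mathrm{Gr})$.
* Split $E$ formally into line bundles $1+\xi_1,\dots,1+\xi_s$. Then $K^0(\mathrm{Gr})$ is the ring of symmetric polynomials in $\xi$, modulo the complete symmetric polynomials of degree greater than $n-s$. The Schur polynomials $\mathsf S_\lambda(\xi)$ with $\lambda$ inside the $s\times(n-s)$ rectangle form a $\mathbb Z$-basis, and the others vanish.

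Restricting $J(u)$ to an $s$-plane gives a nowhere zero section of $\operatorname{Hom}(\gamma\otimes E,\mathbb C^n)$. Its Koszul complex is exact, so
$$\Big(\sum_j(-\gamma)^j[\textstyle\bigwedge^jE]\Big)^n=0.$$
Setting $\gamma=-1$ defines a ring homomorphism $K^0(\mathbb{RP}^{n-1})\to\mathbb Z/2^{e+1}$. Hence $\prod_j(2+\xi_j)^n$ is divisible by $2^{e+1}$ in $K^0(\mathrm{Gr})$.

By the dual Cauchy identity,
$$\prod_j(2+\xi_j)^n=\sum_\lambda2^{sn-|\lambda|}\,\mathsf S_{\lambda'}(1^n)\,\mathsf S_\lambda(\xi).$$
The coefficient of the full rectangle is
$$2^{s^2}\mathsf S_{(s^{n-s})}(1^n)=2^{s^2}\mathsf S_{(s^s)}(1^n).$$
The last factor counts semistandard $s\times s$ tableaux with entries at most $n$. It lies between $1$ and $n^{s^2}$. Thus $2^{n/2}\le2^{e+1}\le(2n)^{s^2}$. ∎

**Lemma 9.** *Let $\varphi$ be a smooth odd function on $S^{n-1}$. Suppose its Hessian at a critical point $u$ has nullity $m>k^2$. Then there are arbitrarily $C^\infty$-small odd functions $\psi$ such that $\varphi+\psi$ has $2^k$ nondegenerate critical points arbitrarily near $u$.*

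*Proof.* Use local coordinates centred at $u$. Let $\Gamma$ be the third derivative of $\varphi$, as a symmetric trilinear form on the kernel $\mathbb R^m$ of the Hessian.

We first find a $k$-dimensional subspace $W\subset\mathbb R^m$ on which $\Gamma$ vanishes, by a Borsuk–Ulam argument as in [DK]. For unit vectors $v_1,\dots,v_k$, consider the functions $\langle v_i,v_j\rangle$ with $i<j$, and $\Gamma(v_i,v_j,v_l)$ with $i\le j\le l$. They form a section of a sum of line bundles over $(\mathbb{RP}^{m-1})^k$.

The first Stiefel–Whitney classes of these line bundles are the nonzero linear forms $t_i+t_j$ and $t_i+t_j+t_l$ over $\mathbb F_2$. Each $t_i$ occurs in $k(k+1)/2<m$ of them. So their product is nonzero in $\mathbb F_2[t_1,\dots,t_k]/(t_1^m,\dots,t_k^m)$. The section therefore has a zero, and we let $W$ be the span of the corresponding $v_i$.

Add a small quadratic form to $\varphi$ so that the kernel of the Hessian is exactly $W$. In coordinates $(x,y)\in W\oplus W^\perp$, solve $\partial_y\varphi=0$ for $y=y(x)=O(|x|^2)$. Since $\Gamma|_W=0$, we have $\varphi(x,y(x))=\varphi(0)+O(|x|^4)$.

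Now add $\delta\sum_{j=1}^k(x_j^3/3-t^2x_j)$, with $\delta>0$ small. This does not change $y(x)$. Put $x=t\xi$, subtract $\varphi(0)$, and divide by $\delta t^3$. As $t\to0$, the reduced function converges in $C^\infty$ to $\sum_j(\xi_j^3/3-\xi_j)$, which has $2^k$ nondegenerate critical points. These persist for small $t$.

Finally, multiply the added polynomials by a fixed cutoff equal to $1$ near $u$, and extend oddly. ∎

*Proof of Theorem 3 for sections.* For $p\in\operatorname{int}K$, consider the odd function
$$A_{K,p}(u)=\operatorname{vol}\{x\in K:\langle x-p,u\rangle\ge0\}-\tfrac12\operatorname{vol}K.$$
We use the following known facts; see [PTW], [R] and [WXY, §§2–3].

* A point $u$ is critical for $A_{K,p}$ exactly when $p$ is the centroid of $K\cap(p+u^\perp)$.
* Let $\rho_{K,p}$ be the radial function of $K$ about $p$, and let $\mathcal T$ be the hemispherical transform. Then $A_{K,p}=\frac1n\mathcal T\big((\rho_{K,p}^n)_{\mathrm{odd}}\big)$.
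* $\mathcal T$ is a continuous bijection of $C^\infty_{\mathrm{odd}}(S^{n-1})$. Its inverse is continuous by the open mapping theorem.

In particular, $A_{K,p}\in C^\infty$ depends continuously on $(K,p)$. Consider the bodies for which some $A_{K,p}$ has at least $2^k$ antipodal pairs of nondegenerate critical points. They form an open set, and we show that it is dense.

Given $K\in\mathcal K^n_+$, fix an interior point $o$. Let $c(u)$ be the centroid of $K\cap(o+u^\perp)$. The map $c$ is continuous and even, and $u$ is a critical point of $A_{K,c(u)}$. Let $J(u)$ be the Hessian there, viewed as an endomorphism of $u^\perp$ and extended by $J(u)u=0$. Then $J$ is continuous and odd.

Apply Lemma 8 with $s=k^2+2$. For some $u$, the Hessian on $u^\perp$ has nullity greater than $k^2$. Put $p=c(u)$, and take $\psi$ from Lemma 9 applied to $A_{K,p}$. As in the exact realization of [JZ], define $K'$ by
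$$\rho_{K',p}^n=\rho_{K,p}^n+n\,\mathcal T^{-1}\psi.$$
For small $\psi$, the body $K'$ lies in $\mathcal K^n_+$, is close to $K$, and has $A_{K',p}=A_{K,p}+\psi$. This proves density.

*Proof of Theorem 3 for affine diameters.* Split the $1$-homogeneous support function into even and odd parts, $h_K=h^++h^-$. Then $h^+>0$ on the sphere. The affine diameter with normals $\pm u$ has endpoints $\nabla h^-(u)\pm\nabla h^+(u)$. Distinct pairs $\pm u$ give distinct diameters. This time use the odd function
$$A_{K,p}(u)=\frac{h^-(u)-\langle p,u\rangle}{h^+(u)}.$$
A point $u$ is critical exactly when $p=\nabla h^-(u)-A_{K,p}(u)\nabla h^+(u)$. So every critical point with $|A_{K,p}(u)|<1$ gives an affine diameter through $p$. Having $2^k$ nondegenerate pairs of such points, for some interior $p$, is an open condition on $K$.

The midpoint $c(u)=\nabla h^-(u)$ is an interior point, continuous and even in $u$. By Euler's identity, $u$ is a critical point of $A_{K,c(u)}$ with critical value $0$. Lemmas 8 and 9 apply as before, and the new critical values are close to $0$. The perturbation $\psi$ is realized by replacing $h_K$ with $h_K+h^+\psi$ on the sphere. This proves density.

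The intersection of the two open dense sets is the set required in Theorem 3. ∎
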